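\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Minimizing corners in the biharmonic Alt--Caffarelli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture that the angular solution of opening $\approx 1.43\pi$ is a global minimizer of the biharmonic Alt--Caffarelli functional. We also describe planar free boundaries near the points where a connected part of the zero set becomes thin.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a fourth order version of the one-phase free boundary problem. We show that its minimizers have corners already in the plane.

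One way to picture the problem is through slow viscous flow. Let $u$ be the stream function of a planar Stokes flow past a body on which $u=|\nabla u|=0$. Then $\Delta u$ is the vorticity and $\int|D^2u|^2$ measures the dissipated energy. On the boundary of a body of least drag for its area, the vorticity has constant modulus \cite{Pi}. In a uniform stream it takes opposite signs on the two sides of the body, so it has to jump somewhere. Richardson \cite{R} solved this overdetermined problem and found a profile with two tips of angle about $102.6^\circ$. We ask whether such a tip minimizes the energy or is only stationary.

\subsection{The model}
For an open set $\Omega\subset\R^n$, $n\ge2$, let
\[
J(u,\Omega):=\int_\Omega\left(|D^2u|^2+\chi_{\{u\ne0\}}\right)dx .
\]
We call $u\in H^2_{loc}(\Omega)$ a \emph{minimizer} if $J(u,B)\le J(w,B)$ whenever $B\Subset\Omega$ is open and $w-u\in H^2_0(B)$, and a \emph{global minimizer} if in addition $\Omega=\R^n$. Replacing $|D^2u|^2$ by $(\Delta u)^2$ does not change these notions. Minimizers are of class $C^1$, and we set
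\[
K:=\{u=0,\ \nabla u=0\},\qquad P:=\Omega\setminus K,\qquad Z:=\operatorname{int}K,\qquad F:=K\setminus Z .
\]
The set $F$ is the free boundary. We write $K(u)$, $F(u)$, etc.\ when several functions are involved.

The rescalings $u_{x,r}(y):=r^{-2}u(x+ry)$ preserve minimality. A \emph{cone} is a nonzero global minimizer which is homogeneous of degree two. Lamboley and Nahon \cite{LN} showed that, up to a rotation and a sign, a cone in $\R^2$ must be the \emph{flat} solution $\frac12(x_2^+)^2$, a quadratic polynomial, or the \emph{angular} solution
\[
V:=\frac{r^2}{4}\left(1-\cos2\theta-\frac{2\theta-\sin2\theta}{\omega}\right)\chi_{\{0<\theta<\omega\}} .
\]
Here $\omega\approx1.43\pi$ is the root of $\tan\omega=\omega$ in $(\pi,2\pi)$. In the sector, $\Delta V=1-2\theta/\omega$ goes from $1$ on one edge to $-1$ on the other, and $2\pi-\omega$ is Richardson's angle.

A point of $F$ is called \emph{flat}, or a \emph{corner}, if its blow-ups are of the first, respectively the last kind. It is called \emph{positive} (\emph{negative}) if all its blow-ups are nonnegative (nonpositive).

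\subsection{Some related works}
The second order problem goes back to Alt and Caffarelli \cite{AC}. Its planar free boundaries are smooth, and De Silva and Jerison \cite{DJ} found a singular minimizing cone in $\R^7$. Dipierro, Karakhanyan and Valdinoci \cite{DKV} studied a biharmonic functional with $\chi_{\{u>0\}}$ and discovered a planar monotonicity formula in the spirit of Weiss \cite{W}. Grunau and M\"uller \cite{GM1} proved that minimizers of $J$ are $C^{1,\alpha}$ for all $\alpha<1$.

The work closest to this one is \cite{LN}. There it is shown that a planar free boundary is analytic near flat points and consists of two $C^{1,\alpha}$ arcs near a corner. The $C^{1,1}$ regularity of $u$, and the structure of $F$ near the \emph{junction points}, where a nontrivial zero set pinches to a line, are left open. So is the question of whether corners occur at all. In \cite{GM2} the flat solution and the polynomials with $|\Delta u|\ge1$ are shown to be global minimizers, while the minimality of $V$ is recorded as a conjecture, see \cite[Section 1.1]{GM2}. The inequality $|\Delta u|^2+\chi_{\{u\ne0\}}\ge2|\Delta u|$, which underlies those results, is strict for $V$ inside its sector.

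Our strategy is taken from the work of De Silva and Savin \cite{DS} on harmonic graphs with junctions. They show that a certain singular cone is minimizing without comparing it to any competitor. Instead, they prescribe two different one-dimensional solutions at the ends of a long rectangle. The free boundary must change type along the way, and their classification leaves a single possible blow-up where it does. A related indirect argument was used for the Mumford--Shah cracktip in \cite{BD}.

For $J$ the two types are the two signs. However, the classification now leaves a second way for the sign to change, namely through points with polynomial blow-ups, where the zero set may be very irregular. Most of our work goes into excluding this.

\subsection{Main results}
Our main theorem settles the conjecture.

\begin{thm}[Minimality]\label{T1}
$V$ is a global minimizer in $\R^2$, and in every bounded open set it is the only minimizer with its own boundary data. Its trivial extension to $\R^n$ is a global minimizer for all $n\ge3$.
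\end{thm}

The blow-up analysis requires the following estimate, which holds in all dimensions. Constants that depend only on $n$ are called universal.

\begin{thm}[Optimal regularity]\label{T2}
If $u$ is a minimizer in $B_1\subset\R^n$, then
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le C\left(1+\|D^2u\|_{L^2(B_1)}\right),
\]
with $C$ universal.
\end{thm}

The remaining results are for $n=2$. A \emph{continuum} is a compact connected set with more than one point. The next theorem is the key step.

\begin{thm}[The sign changes only at corners]\label{T3}
Let $u$ be a minimizer and let $\Gamma\subset F$ be a continuum. Then $\Gamma$ contains at most finitely many corners. Every other point of $\Gamma$ is positive or negative, and the sign is locally constant on the set of these points.
\end{thm}

It implies that corners cannot be perturbed away, and it leads to a Bernstein-type theorem.

\begin{thm}\label{T4}
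a) For each $s\in(0,1)$ there is $\eps>0$ such that any minimizer in $B_1$ with $\|u-V\|_{H^1(B_1)}\le\eps$ has a corner in $\overline B_s$.

b) Let $U\not\equiv0$ be a global minimizer in $\R^2$ with $D^2U\in L^\infty$, whose zero set has positive upper density at infinity. Then, up to a rigid motion and a sign, $U$ is $\frac12(x_2^+)^2$ or $V$.
\end{thm}

The $\eps$-regularity theorem of \cite{LN} near $V$ assumes that the density at the center is at least that of $V$. By part a), this always holds after a small translation.

Finally we consider the junction points. Let $S:=\overline Z\cap\Omega$. Outside $S$ the function $u$ is biharmonic, and $\p S$ denotes the boundary of $S$ relative to $\Omega$.

\begin{thm}[Junction points]\label{T5}
Let $u$ be a minimizer in a simply connected domain $\Omega\subset\R^2$.

a) Assume that $x_0\in\p S$ is not a corner and that $S\cap B_\delta(x_0)$ is contained in a continuum $K_0\subset S$, for some $\delta>0$. Then, near $x_0$, the set $\p S$ is an analytic arc, a pair of tangent analytic arcs meeting only at $x_0$, or an analytic cusp.

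b) For every continuum $\Gamma\subset S$, the assumptions of a) hold at all but finitely many points of $\Gamma\cap\p S$.
\end{thm}

By an analytic cusp we mean a curve $t\mapsto\phi(t)$, $|t|<\rho$, with $\phi$ analytic and $\phi'(0)=0\ne\phi''(0)$. In particular, if $S$ is compact and has finitely many components, then $\p S$ is analytic outside finitely many corners, cusps and double points. We do not decide whether infinitely many components of $S$ can accumulate at a point.

Section \ref{S2} contains the proof of Theorem \ref{T2} and the basic estimates. In Section \ref{S3} we give a version of the monotonicity formula and recall the list of cones. In Section \ref{S4} we classify the global minimizers for which $P$ is disconnected, and in Section \ref{S5} we deduce Theorem \ref{T3}. Theorems \ref{T1} and \ref{T4} are proved in Section \ref{S6}, and Theorem \ref{T5} in Section \ref{S7}.

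\section{Optimal regularity and non-degeneracy of minimizers}\label{S2}

\subsection{Optimal regularity}
We use repeatedly that $\nabla u$ and $D^2u$ vanish a.e.\ on $\{u=0\}$. Let $b$ be the biharmonic function with $u-b\in H^2_0(B_r)$. By minimality,
\begin{equation}\label{rep}
\int_{B_r}|\Delta(u-b)|^2=\int_{B_r}|D^2(u-b)|^2=\int_{B_r}\left(|D^2u|^2-|D^2b|^2\right)\le|\{u=0\}\cap B_r| .
\end{equation}
Thus a large Hessian forces the zero set to be small, and a small zero set makes $u$ almost biharmonic. We exploit this as Andersson, Lindgren and Shahgholian \cite{ALS} did for the no-sign obstacle problem.

\begin{proof}[Proof of Theorem \ref{T2}]
Fix a point $x\in B_{1/2}$. For the balls $B_r$ centered at $x$, with $r\le1/4$, let
\[
A_r:=\fint_{B_r}D^2u,\qquad\gamma_r^2:=\fint_{B_r}|D^2u-A_r|^2,\qquad z_r^2:=\frac{|\{u=0\}\cap B_r|}{|B_r|}.
\]
Since $D^2b-A_r$ is orthogonal to $D^2(u-b)$, we have $\fint_{B_r}|D^2b-A_r|^2\le\gamma_r^2$. The interior estimates for biharmonic functions give
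\[
|D^2b-A_r|+r|D^3b|\le C_0\gamma_r\quad\text{in }B_{r/2}.
\]
Fix $\vartheta\le\frac12$ with $C_0\vartheta\le\frac12$, and set $L:=\vartheta^{-n/2}$. Using \eqref{rep} we find
\begin{equation}\label{it}
\gamma_{\vartheta r}\le\tfrac12\gamma_r+Lz_r,\qquad|A_{\vartheta r}-A_r|\le L\gamma_r,\qquad(|A_r|-C_0\gamma_r)\,z_{\vartheta r}\le Lz_r .
\end{equation}
The last inequality follows by restricting the integral of $|D^2(u-b)|^2$ to the set $\{u=0\}\cap B_{\vartheta r}$.

Let the index $k$ refer to $r=\vartheta^k/4$. As $z_k\le1$, we have $\gamma_k\le N:=\gamma_0+2L$ for all $k$. Set $M:=|A_0|+C_0N+2L$. If $|A_k|>M$, then $z_{k+1}\le z_k/2$. Suppose that $|A_j|>M$, and let $i<j$ be the last index with $|A_i|\le M$. Then $\sum_{k=i}^jz_k\le3$, hence $\sum_{k=i}^j\gamma_k\le2N+6L$, and
\[
|A_j|\le M+L(2N+6L).
\]
This bounds $|D^2u(x)|$ at every Lebesgue point $x$.
\end{proof}

The same iteration for $\Delta u$ gives a sharp threshold, which is needed only in Section \ref{S7}.

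\begin{lem}\label{thr}
For each $\lambda>1$ there is $\eps>0$ such that, if $u$ is a minimizer in $B_2$ and $\|\Delta u-\lambda\|_{L^2(B_2)}\le\eps$, then $Z\cap B_{1/2}=\emptyset$.
\end{lem}

\begin{proof}
Fix a center in $B_{1/2}$ and define $A_r$, $\gamma_r$ with $\Delta u$ in place of $D^2u$. The function $\Delta b-A_r$ is harmonic, vanishes at the center, and has quadratic mean at most $\gamma_r$. Hence, for any $\vartheta\in(0,1)$, the inequalities \eqref{it} hold with $\vartheta$ in place of $\frac12$ and with some $C_\vartheta$ in place of $C_0$. Choose $\vartheta$ so close to $1$ that $L/\vartheta<\lambda$.

For $r=1$ we have $z_r+\gamma_r+|A_r-\lambda|\le C\eps$. If $\eps$ is small, an induction over $r=\vartheta^k$ gives
\[
z_k\le C\eps\,\vartheta^k,\qquad\gamma_k\le C\eps\,(k+1)\vartheta^k,\qquad A_k-C_\vartheta\gamma_k\ge L/\vartheta,
\]
with $C$ depending on $\vartheta$. So $z_k\to0$, and the center is not in $Z$.
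\end{proof}

\subsection{Non-degeneracy}
Let $B\subset\Omega$ be open. A \emph{piece} of $u$ in $B$ is a function $w=u\chi_D$, where $D\subset B$ is open and $\p D\cap B\subset K$. The function $u$ itself is a piece. Since $u$ and $\nabla u$ are locally Lipschitz and vanish on $\p D\cap B$, we have $w\in C^{1,1}_{loc}(B)$ and $D^2w=\chi_DD^2u$ a.e.

\begin{lem}\label{nd}
Let $w$ be a piece of a minimizer in $B_1\Subset\Omega$. Then
\[
J(w,B_{1/2})\le C\|w\|^2_{H^1(B_1)} .
\]
If $w\not\equiv0$ in $B_{1/4}$, then $J(w,B_{1/2})\ge c$. Here $c,C>0$ are universal.
\end{lem}

\begin{proof}
Let $\frac12\le s<t\le1$, and let $\eta$ be a cutoff function supported in $B_t$ and equal to $1$ in $B_s$. Comparing $u$ with $u-\eta w$ we get
\[
J(w,B_t)\le J((1-\eta)w,B_t)\le C\,J(w,B_t\setminus B_s)+C(t-s)^{-4}\|w\|^2_{H^1(B_1)} .
\]
The first claim follows by hole filling and the usual iteration in $s$ and $t$.

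If $\{w\ne0\}$ fills at most half of $B_1$, the Sobolev--Poincar\'e and H\"older inequalities give
\[
\|w\|^2_{H^1(B_1)}\le C\,|\{w\ne0\}\cap B_1|^{1/n}\int_{B_1}|D^2w|^2 .
\]
Hence, for $x\in B_{1/4}$ and $r\le\frac14$, the quantity $e(r):=r^{-n}J(w,B_r(x))$ satisfies $e(r/2)\le Ce(r)^{1+1/n}$ whenever $e(r)$ is small. If $J(w,B_{1/2})$ is small, then $e(2^{-k})\to0$, and so $w(x)=0$.
\end{proof}

By Lemma \ref{nd} and Theorem \ref{T2}, no point of $F$ is a density point of $K$. Thus $|F|=0$, and \eqref{rep} shows that $u$ is biharmonic in $\Omega\setminus S$.

\begin{lem}[Compactness]\label{cpt}
Let $u_k$ be minimizers which are locally bounded in $C^{1,1}$. A subsequence converges in $C^1_{loc}\cap H^2_{loc}$ to a minimizer $u$, and $\chi_{\{u_k\ne0\}}\to\chi_{\{u\ne0\}}$ in $L^1_{loc}$. Limits of points of $F(u_k)$ belong to $F(u)$, and each compact subset of $Z(u)$ lies in $Z(u_k)$ for $k$ large.
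\end{lem}

\begin{proof}
We may assume that $u_k\to u$ in $C^1_{loc}$. Let $w$ agree with $u$ outside a smooth open set $B\Subset\Omega$. Let $\eta$ be a cutoff function which is equal to $1$ on $B$ and whose support exceeds $B$ by a set of measure $\delta$. Comparing $u_k$ with $\eta w+(1-\eta)u_k$ gives
\[
\limsup J(u_k,B)\le J(w,B)+C\delta,
\]
with $C$ independent of $\delta$. Both terms of $J$ are lower semicontinuous. So $u$ is a minimizer and, taking $w=u$, each term converges. This gives the strong convergence. The last two statements follow from Lemma \ref{nd}.
\end{proof}

From now on, convergence of minimizers is meant in the sense of this lemma.

\section{Monotonicity formula and cones}\label{S3}

In the rest of the paper $n=2$, unless stated otherwise. The formula below is an averaged version of the one in \cite{DKV,LN}. We include the computation because we will apply it to functions which are not known to be minimizers.

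Given $w\in C^{1,1}_{loc}$ and a point $x$, write $w(x+e^t(\cos\theta,\sin\theta))=e^{2t}v(t,\theta)$ and set
\[
\mathcal L:=v_{tt}^2+2v_{t\theta}^2+v_{\theta\theta}^2-4v_\theta^2+\chi_{\{v\ne0\}} .
\]
Fix $\kappa\in C_0^\infty(-1,0)$ with $\kappa\ge0$ and $\int\kappa=1$, and let $\kappa_s(t):=\kappa(t-s)$. We define
\[
W(w,x,e^s):=\iint\Big[\kappa_s\left(\mathcal L-4v_{tt}^2-4v_{t\theta}^2\right)+(\kappa_s''-4\kappa_s'+4\kappa_s)\,v_t^2\Big]\,dt\,d\theta .
\]
Then $W(w,x,r)=W(w_{x,r},0,1)$, and $W$ is continuous in $(w,x,r)$ under the convergence of Lemma \ref{cpt}. We say that $w$ is \emph{critical at $x$} if $J$ is stationary under the deformations
\begin{equation}\label{def}
v(t,\theta)\mapsto v(t+\eps\xi(t),\theta),\qquad\xi\in C_0^\infty .
\end{equation}
Minimizers are critical at every point.

\begin{prop}[Monotonicity formula]\label{mon}
If $w$ is critical at $x$, then $W(w,x,r)$ is nondecreasing in $r$. If it is constant on $(0,\infty)$ and $|w(y)|\le C|y-x|^2$, then $w$ is homogeneous of degree two with respect to $x$.
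\end{prop}

\begin{proof}
In these coordinates $e^{2t}\Delta^2w=(\p_t^2+\p_\theta^2)((\p_t+2)^2+\p_\theta^2)v$, that is,
\[
e^{4t}\Delta^2w=(e^{2t}v_{tt})_{tt}+2(e^{2t}v_{t\theta})_{t\theta}+e^{2t}(v_{\theta\theta\theta\theta}+4v_{\theta\theta}).
\]
Hence $J$ and $\iint e^{2t}\mathcal L$ change by the same amount under perturbations with compact support in $t$. After the change of variable $t\mapsto t+\eps\xi(t)$, criticality gives
\[
\iint e^{2t}\left[-(2\xi+\xi')\mathcal L+4\xi'(v_{tt}^2+v_{t\theta}^2)+\xi''(v_t^2)_t\right]=0 .
\]
With $\xi=e^{-2t}\eta$ this becomes
\[
8\iint\eta\,(v_{tt}^2+v_{t\theta}^2)=-\iint\Big[\eta'\left(\mathcal L-4v_{tt}^2-4v_{t\theta}^2\right)+(\eta'''-4\eta''+4\eta')\,v_t^2\Big].
\]
For $s_1<s_2$, take $\eta\ge0$ with compact support and $\eta'=\kappa_{s_1}-\kappa_{s_2}$. The right hand side is then $W(w,x,e^{s_2})-W(w,x,e^{s_1})$. If $W$ is constant, then $v_t$ is constant, and it must vanish since $v$ is bounded.
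\end{proof}

Next we recall the classification from \cite{LN}, with its short proof. The cones of the form $\frac\lambda2(x\cdot e)^2$, $|e|=1$, are called \emph{nodal}.

\begin{prop}[Planar cones]\label{cones}
Up to a rotation and a sign, a cone $U$ is $\frac12(x_2^+)^2$, $V$, or a quadratic polynomial. The value of $W(U,0,\cdot)$ is $\pi$, $\omega$, $2\pi$ respectively. A polynomial cone with $K\ne\{0\}$ is nodal, with $|\lambda|\ge1$. The nodal cones are the only ones for which $P$ is disconnected.
\end{prop}

\begin{proof}
Write $U=r^2v(\theta)$. On each component of $\{(v,v')\ne0\}$ we have $v''''+4v''=0$. Multiplying by $v$ and integrating shows that $W=|\{v\ne0\}|$. If the component is the whole circle, then $U$ is a polynomial. Otherwise we may take it to be $(0,\ell)$, and there
\[
v=a(1-\cos2\theta)+b(2\theta-\sin2\theta).
\]
The system $v(\ell)=v'(\ell)=0$ has determinant $8\sin\ell\,(\sin\ell-\ell\cos\ell)$. If $\sin\ell=0$, then $b=0$ and so $\ell=\pi$. If not, then $\ell=\omega$ and $b=-a/\omega$. Thus there is a single arc, of length $\pi$ or $\omega$, or there are two arcs of length $\pi$. In the last case $U$ is biharmonic by \eqref{rep}, hence nodal.

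Now deform the part of $U$ in one sector by the flow of a vector field $X$ supported near a point of an edge. By Hadamard's formula, $J$ changes at the rate $\int(1-(\Delta U)^2)\,X\cdot\nu$, where the integral is over the edge and $\nu$ is the outer normal. Inward deformations are always admissible, so $|\Delta U|\ge1$ on the edge. Equality holds if $U$ vanishes on the other side. This fixes the constants.
\end{proof}

Let $u$ be a minimizer and $x\in F$. By the results so far, the blow-ups of $u$ at $x$ are cones, and
\[
\Theta(x):=W(u,x,0^+)\in\{\pi,\omega,2\pi\}.
\]
In the same way, if $U$ is a global minimizer with bounded Hessian and $x\in F(U)$, then its blow-downs are cones and they do not depend on $x$. So $W(U,x,\infty)\in\{\pi,\omega,2\pi\}$ does not depend on $x$ either.

Suppose now that $u_k\to u$, $x_k\in F(u_k)$, $x_k\to x$ and $r_k\to0$. Any limit $U$ of $(u_k)_{x_k,r_k}$ is a global minimizer with bounded Hessian and $0\in F(U)$. Since $W(u_k,x_k,\delta)\to W(u,x,\delta)$ for each small $\delta$, monotonicity gives
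\begin{equation}\label{usc}
\pi\le W(U,0,r)\le\Theta(x)\quad\text{for all }r>0,\qquad\limsup\Theta_{u_k}(x_k)\le\Theta(x).
\end{equation}

\section{Global minimizers with disconnected support}\label{S4}

A \emph{one-dimensional solution} is a minimizer of the form
\begin{equation}\label{1d}
\tfrac\lambda2\dist(x,\Sigma)^2,\qquad\lambda\ne0,
\end{equation}
where $\Sigma$ is a line, a closed strip, or a closed half-plane. By Proposition \ref{cones} we have $|\lambda|\ge1$, with equality unless $\Sigma$ is a line. This section is devoted to the following Liouville theorem.

\begin{prop}\label{liou}
Let $U$ be a global minimizer with $D^2U\in L^\infty$. If $P(U)$ is disconnected, then $U$ is a one-dimensional solution and $\Sigma$ is a line or a strip.
\end{prop}

The idea is to apply the monotonicity formula to each part of $U$ separately. First we check that the parts do not interact.

\begin{lem}\label{touch}
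Let $u$ be a minimizer, and let $P$ be the disjoint union of two open sets $D_1$, $D_2$. If $x\in\Omega\cap\overline D_1\cap\overline D_2$, then $\Theta(x)=2\pi$.
\end{lem}

\begin{proof}
Along a common sequence, the blow-ups at $x$ of the pieces $u\chi_{D_i}$ converge in $C^1_{loc}$ to functions $\bar U_1$, $\bar U_2$. These are nonzero by Lemma \ref{nd}. The open sets $P(\bar U_1)$ and $P(\bar U_2)$ are disjoint, and $\bar U_1+\bar U_2$ is a cone. For this cone $P$ is disconnected, so it is nodal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liou}]
If $\Theta(x)=2\pi$ at some $x\in F$, then $W(U,x,\cdot)$ is constant. Hence $U$ is a translate of a cone, which must be nodal. So assume that $\Theta<2\pi$ on $F$.

Write $P$ as the disjoint union of two nonempty open sets $D_1$, $D_2$. Let $U_i:=U\chi_{D_i}$ and pick $x_i\in\p D_i$. By Lemma \ref{touch}, the closures of $D_1$ and $D_2$ are disjoint. A small deformation \eqref{def} of $U_1$ therefore stays away from $\overline D_2$, and adding $U_2$ to it gives a competitor for $U$. It follows that $U_1$ is critical at $x_1$, and likewise $U_2$ is critical at $x_2$. Also $U_i=U$ near $x_i$, so
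\[
W(U_i,x_i,0^+)=\Theta(x_i)\ge\pi .
\]

Now we blow down. As in Lemma \ref{touch}, along some sequence $R_k\to\infty$ the rescalings $(U_i)_{x_i,R_k}$ converge to nonzero functions $\bar U_i$, with $P(\bar U_1)\cap P(\bar U_2)=\emptyset$, whose sum is a nodal cone. Thus
\[
\bar U_1=\tfrac\lambda2\big((x\cdot e)^+\big)^2,\qquad\bar U_2=\tfrac\lambda2\big((x\cdot e)^-\big)^2 .
\]
Off the line $x\cdot e=0$, the characteristic functions of the rescaled sets $D_i$ converge pointwise to those of the two half-planes. Since the rescalings of $U$ converge strongly in $H^2_{loc}$, so do those of $U_i$, and
\[
W(U_i,x_i,\infty)=W(\bar U_i,0,1)=\pi .
\]
By Proposition \ref{mon}, $U_i$ is homogeneous with respect to $x_i$. Hence $U_i=\bar U_i(\cdot-x_i)$, and $U$ has the form \eqref{1d} with $\Sigma$ a strip.
\end{proof}

\section{The sign of the free boundary}\label{S5}

In this section we prove Theorem \ref{T3}. We follow the sign through the quantity
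\[
m(u,x,r):=\fint_{B_r(x)}\Delta u,
\]
which is continuous in $(u,x,r)$. If $U$ is a one-dimensional solution and $0\in\p\Sigma$, then $m(U,0,1)$ has the sign of $\lambda$ and modulus at least $\frac12$. On the other hand, $m(V,0,1)=0$. We begin with the flat points.

\begin{lem}\label{flat}
Let $u_k\to u$, $x_k\in F(u_k)$ and $x_k\to x$, where $x$ is a flat point of $u$. Then $x$ is positive or negative, and for $k$ large $x_k$ is a flat point of $u_k$ with the same sign.
\end{lem}

\begin{proof}
By \eqref{usc}, $x_k$ is flat for $k$ large, and every limit of $(u_k)_{x_k,r_k}$ with $r_k\to0$ is a flat cone. So there is $\delta>0$ such that $|m(u_k,x_k,r)|\ge\frac14$ for all $r\le\delta$ and all large $k$. The same bound then holds for $m(u,x,r)$. By continuity in $r$, the signs of $x_k$ and $x$ are those of $m(u_k,x_k,\delta)$ and $m(u,x,\delta)$, and these agree for $k$ large.
\end{proof}

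In particular, the free boundary points near a flat point are flat. So are those near a corner $x_0$, except for $x_0$ itself. To see this, let $x_k\to x_0$ and apply the lemma to $u_{x_0,|x_k-x_0|}$.

The main result of the section is the following.

\begin{prop}\label{key}
Let $u$ be a minimizer, let $\Gamma\subset K$ be a continuum, and assume that $x_0\in\Gamma\cap F$ is not a corner. If $x_k\in\Gamma\cap F$, $x_k\to x_0$ and $r_k\to0$, then every limit of $u_{x_k,r_k}$ is a one-dimensional solution.
\end{prop}

Since $\Gamma$ is connected, it meets all small circles centered at the points $x_k$. Therefore:
\begin{equation}\label{nodal}
\text{if such a limit $U$ has $W(U,0,\cdot)\equiv2\pi$, then $U$ is a nodal cone.}
\end{equation}
The next lemma shows that $\Gamma$ separates the two sides of this cone, unless we are at $x_0$ itself.

\begin{lem}[Separation]\label{sep}
Let $\Gamma\subset K$ be a continuum, and let $x_0\in\Gamma\cap F$ with $\Theta(x_0)=2\pi$. There is $\delta>0$ with the following property. Suppose that $x\in\Gamma\cap F$ and
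\[
0<d:=|x-x_0|<\delta,\qquad0<r\le d/4,\qquad W(u,x,\delta r)\ge2\pi-\delta .
\]
Then there is a unit vector $\nu$ such that $u_{x,r}$ is $\frac1{10}$-close in $C^1(B_2)$ to a nodal cone $\frac\lambda2(y\cdot\nu)^2$, and the points $x\pm r\nu$ lie in different components of $B_{d/2}(x)\setminus\Gamma$.
\end{lem}

\begin{proof}
\emph{Step 1.} Fix a small universal $\eps$. By compactness, \eqref{usc} and \eqref{nodal}, there is $\delta_1>0$ such that $u_{y,s}$ is $\eps$-close in $C^1(B_3)$ to a nodal cone whenever
\[
y\in\Gamma\cap F,\qquad|y-x_0|\le\delta_1,\qquad s\le\delta_1,\qquad W(u,y,\delta_1s)\ge2\pi-\delta_1 .
\]
For such $(y,s)$, the matrix $\fint_{B_s(y)}D^2u$ is $C\eps$-close to $\lambda e\otimes e$ with $|\lambda|\ge1$, by the divergence theorem. Its eigenvalue of largest modulus is thus simple. We can choose a corresponding unit eigenvector $\nu_y(s)$ which is continuous on any interval of such $s$, and
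\begin{equation}\label{thin}
K\cap B_{3s}(y)\subset\{z:\ |(z-y)\cdot\nu_y(s)|\le C\eps s\}.
\end{equation}
This applies to $y=x_0$ for all $s\le\delta_1$. If $\delta\le\delta_1$, by monotonicity it also applies to $y=x$ for all $s\in[r,d]$.

\emph{Step 2.} Let $\tau(s):=\nu_{x_0}(s)^\perp$. By \eqref{thin}, the set $\Gamma\cap\overline B_{\delta_1}(x_0)\setminus\{x_0\}$ is the disjoint union of the two relatively closed sets
\[
\Gamma^\pm:=\{z\in\Gamma:\ 0<|z-x_0|\le\delta_1,\ \pm(z-x_0)\cdot\tau(|z-x_0|)>0\}.
\]
We claim that if $x_0\in\overline{\Gamma^+}$, then $\Gamma^+$ crosses all sufficiently small closed annuli centered at $x_0$. By this we mean that it contains a continuum which lies in the annulus and meets both of its boundary circles.

Indeed, take $z_j\in\Gamma^+$ with $z_j\to x_0$. For $0<a<|z_j-x_0|$, consider the component of $z_j$ in $\Gamma\cap\{a\le|z-x_0|\le\delta_1\}$. It lies in $\Gamma^+$ and, since $\Gamma$ is a continuum, it meets one of the two circles. If for some $j$ it meets the inner circle for every $a$, the claim holds for the annuli inside $B_{|z_j-x_0|}(x_0)$. Otherwise every $z_j$ is joined in $\Gamma^+$ to the outer circle, and the claim holds again.

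The same is true for $\Gamma^-$. So, if $\delta$ is small, the one of the two sets which contains $x$, say $\Gamma^+$, crosses the annulus $\{d/4\le|z-x_0|\le2d\}$.

\emph{Step 3.} The averages of $D^2u$ over $B_{d/4}(x)$ and over $B_s(x_0)$, for $d/4\le s\le2d$, are all $C\eps$-close to one matrix $\lambda e\otimes e$. Hence $\tau(s)$ is $C\eps$-close to $\tau(d)$ for these $s$, and $\nu_x(d/4)$ is $C\eps$-close to $\pm\tau(d)^\perp$. The crossing continuum then lies within distance $C\eps d$ of the segment from $x_0+\frac d4\tau(d)$ to $x_0+2d\,\tau(d)$, and it joins the two ends. Moreover $|x-x_0-d\,\tau(d)|\le C\eps d$. So $\Gamma$ separates the points $x\pm\frac d4\nu_x(d/4)$ in $B_{d/2}(x)$.

By \eqref{thin}, the two curves $s\mapsto x\pm s\,\nu_x(s)$, $r\le s\le d/4$, do not meet $K$. The conclusion follows with $\nu=\nu_x(r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
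Let $u_{x_k,r_k}\to U$. We pass to subsequences freely. If $x_0$ is flat, then $U$ is flat by \eqref{usc}. If $\Theta(x_0)=\Theta(x_k)=2\pi$, then $U$ is nodal by \eqref{usc} and \eqref{nodal}. It remains to treat the case
\[
\Theta(x_0)=2\pi,\qquad\Theta(x_k)\le\omega,\qquad d_k:=|x_k-x_0|>0 .
\]

The functions $u_{x_0,d_k}$ converge to a nodal cone, and $(x_k-x_0)/d_k$ converges to a point on its line. Hence $W(u,x_k,sd_k)\to2\pi$ for each $s>0$. Fix $\omega^*\in(\omega,2\pi)$. There are radii $\rho_k=o(d_k)$ with
\[
W(u,x_k,\rho_k)=\omega^* .
\]
Let $U^*$ be the limit of $u_{x_k,\rho_k}$. Then $W(U^*,0,1)=\omega^*$, which forces $W(U^*,0,\infty)=2\pi$.

Let $\delta$ be as in Lemma \ref{sep}, and choose $L$ with $W(U^*,0,\delta L)>2\pi-\delta$. For $k$ large the lemma applies at $x_k$ with $r=L\rho_k$. In the limit we obtain two points $\pm L\nu\in P(U^*)$. A path joining them in $P(U^*)$ would lie in $P(u_{x_k,\rho_k})$ for $k$ large. Since $d_k/\rho_k\to\infty$, this would contradict the lemma. So $P(U^*)$ is disconnected, and by Proposition \ref{liou} the function $U^*$ is one-dimensional. As $W(U^*,0,1)<2\pi$, its zero set is a strip, and $W(U^*,0,0^+)=\pi$.

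We now compare $r_k$ with $\rho_k$. If $r_k/\rho_k\to0$, monotonicity gives $W(U,0,\cdot)\equiv\pi$, and $U$ is flat. If $r_k/\rho_k\to\infty$, it gives $W(U,0,\cdot)\equiv2\pi$, and $U$ is nodal. Otherwise $U$ is a rescaling of $U^*$.
\end{proof}

\begin{cor}\label{sign}
Under the assumptions of Proposition \ref{key}, there are $\delta>0$ and $\sigma\in\{1,-1\}$ such that
\[
\sigma\,m(u,x,r)\ge\tfrac14\qquad\text{for all }x\in\Gamma\cap F\cap B_\delta(x_0),\quad r\le\delta .
\]
None of these points $x$ is a corner, and all of them have sign $\sigma$.
\end{cor}

\begin{proof}
Proposition \ref{key} gives $|m|\ge\frac14$ for $x\in\Gamma\cap F$ near $x_0$ and $r$ small. The sign of $m$ is then constant, by continuity in $r$ and by continuity in $x$ for one fixed $r$. At a corner $m\to0$ as $r\to0$. At the other points of $\Gamma\cap F$ the blow-ups are flat or nodal, and they have the sign of $m$.
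\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Corners do not accumulate at a corner, by the remark after Lemma \ref{flat}. The corners in $\Gamma$ do not accumulate at any other point, by Corollary \ref{sign}. Since $\Gamma$ is compact, they are finite in number. The remaining assertions are contained in Corollary \ref{sign}.
\end{proof}

\section{Minimality of $V$}\label{S6}

We now carry out the rectangle construction of \cite{DS}. There the maximum principle is used to keep the free boundary away from the boundary of the rectangle. It is not available here, and we use energy estimates instead.

\begin{prop}\label{exist}
There exists a minimizer with a corner.
\end{prop}

The continuum to which we apply Theorem \ref{T3} comes from the following lemma.

\begin{lem}\label{top}
Let $u$ be a minimizer in $\Omega$, and let $Q\subset\Omega$ be a closed disk or rectangle. Let $K_0$ be a component of $K\cap Q$ and $G$ a component of $Q\setminus K_0$. Then $\Gamma:=\overline G\cap K_0$ is a compact connected subset of $F$. It meets every connected subset of $Q$ which intersects both $G$ and $K_0$.
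\end{lem}

\begin{proof}
The set $\Gamma$ is the boundary of $G$ relative to $Q$, which gives the last statement. The closed sets $\overline G$ and $Q\setminus G$ are connected and cover $Q$. Their intersection $\Gamma$ is then connected, because $Q$ is unicoherent (see \cite{Ku}). A point of $K_0\cap Z$ has a neighborhood in $Q$ which is contained in $K_0$, so it is not in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\varphi$ be smooth, with $\varphi=\pm1$ for $\pm x_1\ge1$ and $\varphi'>0$ in $(-1,1)$. Set
\[
\phi(x):=\tfrac12\varphi(x_1)(x_2^+)^2,\qquad\mathcal R:=(-M,M)\times(-H,1),
\]
with $H$ and then $M$ to be chosen large. Let $u$ minimize $J(\cdot,\mathcal R)$ in $\phi+H^2_0(\mathcal R)$, and extend it by $\phi$ outside $\mathcal R$.

\emph{Step 1: the energy excess is bounded.} For a.e.\ $x_1$ with $1<|x_1|<M$, let $f:=u(x_1,\cdot)$ and $\sigma:=\operatorname{sign}x_1$. Since $\int_{-H}^1f''=\sigma$,
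\begin{equation}\label{slice}
\int_{-H}^1\left(f''^2+\chi_{\{f\ne0\}}\right)=2+E(x_1),\qquad E(x_1):=\int_{-H}^1\chi_{\{f\ne0\}}(f''-\sigma)^2 .
\end{equation}
Comparing $u$ with $\phi$ we obtain
\begin{equation}\label{exc}
J(u,\mathcal R\cap\{|x_1|<1\})+\int_{\mathcal R\cap\{|x_1|>1\}}\left(u_{11}^2+2u_{12}^2\right)+\int_{1<|x_1|<M}E\,dx_1\le C_0,
\end{equation}
with $C_0$ independent of $M$ and $H$.

\emph{Step 2: $u$ vanishes on a horizontal segment.} We claim that
\[
\int_{-H}^{-2}\left(f''^2+\chi_{\{f\ne0\}}\right)\le3E .
\]
If $f=f'=0$ at some $s\in[-2,1]$, then $\int_{-H}^sf''=0$, so the energy of $f$ below $s$ is at most $E$. Otherwise $f\ne0$ a.e.\ in $[-2,1]$. Then $2+E\ge3$, that is, $2+E\le3E$. This proves the claim.

By \eqref{exc} we get $J(u,\mathcal R\cap\{x_2<-2\})\le3C_0$. We fix $H$ so large, independently of $M$, that one of the horizontal slabs of height $2$ in this region has energy below the threshold in Lemma \ref{nd}. Then, for some $h\in[3,H-1]$,
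\[
[-M+1,M-1]\times\{-h\}\subset Z .
\]

\emph{Step 3: both signs occur.} By \eqref{exc}, there is $a\in[2,M-2]$ such that the column $\{|x_1-a|<1\}$ contributes at most $C/M$ to the left hand side. Translate this column to $\mathcal C:=(-1,1)\times(-H,1)$ and let $M\to\infty$. The translates of $u$ have energy $4+o(1)$ in $\mathcal C$. Along a subsequence they converge to a function $\bar u$ with $J(\bar u,\mathcal C)\le4$ and with the same data on the top and the bottom. The convergence is weak in $H^2(\mathcal C)$, uniform in $\overline{\mathcal C}$, and in the sense of Lemma \ref{cpt} in the interior.

By \eqref{slice}, almost every slice of $\bar u$ solves $f''=\chi_{\{f\ne0\}}$, with $f(-H)=f'(-H)=0$ and $f'(1)=1$. Hence $\bar u=\frac12(x_2^+)^2$. It follows that the points of $F(u)$ on the segment $\{a\}\times[-h,1)$ converge, after the translation, to the origin. By Lemma \ref{flat}, they are positive flat points if $M$ is large.

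In the same way we find $b\in[2,M-2]$ such that all points of $F(u)$ on $\{-b\}\times[-h,1)$ are negative flat points. We now fix $M$.

\emph{Step 4: the top is not reached.} Let $Q:=[-b,a]\times[-h,1-\delta]$, and let $K_0$ be the component of $K\cap Q$ which contains the bottom side. We claim that, for $\delta$ small, $K_0$ does not meet the top side.

Suppose it does, at a point $p$. For $2\delta<r<\frac12$, the circle $\p B_r(p)$ meets $K_0$, where $\nabla u=0$. It also has an arc in $\{1<x_2<2\}$, where $|\nabla u|=|\nabla\phi|\ge c>0$. So, for a.e.\ such $r$,
\[
c^2\le\Big(\int_{\p B_r(p)}|D^2u|\Big)^2\le2\pi r\int_{\p B_r(p)}|D^2u|^2 .
\]
Dividing by $r$ and integrating gives
\[
c^2\log\frac1{4\delta}\le2\pi\int_{(-M,M)\times(-H,2)}|D^2u|^2,
\]
which is false for $\delta$ small.

\emph{Step 5: conclusion.} Let $G$ be the component of $Q\setminus K_0$ which contains the top side. Lemma \ref{top} gives a continuum $\Gamma\subset F$ which meets both lateral sides of $Q$. By Step 3 it contains a positive point and a negative point. By Theorem \ref{T3} it contains a corner.
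\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
a) Let $u_k$ be minimizers with $u_k\to V$ in $H^1(B_1)$. By Lemma \ref{nd} and Theorem \ref{T2}, they converge in the sense of Lemma \ref{cpt}. Remove from $\p B_s$ two short open arcs centered on the edges of $V$. For $k$ large, one of the two remaining arcs lies in $Z(u_k)$ and the other one in $P(u_k)$.

Apply Lemma \ref{top} in $Q=\overline B_s$, with $K_0$ containing the first of these arcs and $G$ containing the second. We obtain a continuum in $F(u_k)$ which meets both short arcs. By Lemma \ref{flat}, it meets them at flat points of opposite signs. Theorem \ref{T3} gives a corner.

b) By assumption, $F(U)\ne\emptyset$ and some blow-down of $U$ is not a polynomial. So $W(U,x,\infty)$ is $\pi$ or $\omega$. In the first case let $x$ be any point of $F(U)$. In the second case $U$ has a corner $x$, by part a). Either way $W(U,x,\cdot)$ is constant, and $U$ is a translate of a flat or an angular cone.
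\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A blow-up at the corner given by Proposition \ref{exist} is a global minimizer. Up to a rotation and a sign, it is $V$.

Let $w$ minimize $J$ in a bounded open set $B$, with $w-V\in H^2_0(B)$, and extend it by $V$. Then $w$ has the same energy as $V$ in all large disks, so it is a global minimizer. Its Hessian is bounded, by Theorem \ref{T2}. By Theorem \ref{T4} b), it is a translate of a cone. Since it agrees with $V$ outside a bounded set, $w=V$.

For $n\ge3$, write $x=(x',x'')\in\R^2\times\R^{n-2}$. Any competitor satisfies $|D^2w|\ge|D^2_{x'}w|$, and we apply the planar result on a.e.\ slice $\{x''=\text{const}\}$.
\end{proof}

\section{Regularity near junction points}\label{S7}

In this section we prove Theorem \ref{T5}. We identify $\R^2$ with $\mathbb C$ and write $h:=\Delta u$, which is harmonic in $\Omega\setminus S$. The plan is to build a Schwarz function for $\p S$, that is, a holomorphic function with boundary values $\bar z$. The local pictures are then the ones found by Sakai \cite{Sa} for boundaries with a Schwarz function. Complex potentials were used for smooth Stokes profiles in \cite{R}.

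First we identify the boundary values of $h$.

\begin{lem}\label{hone}
Let $x_0$ and $K_0$ be as in Theorem \ref{T5} a), with $x_0$ a positive point. If $\delta$ is small, then $h(z)\to1$ uniformly as $\dist(z,S)\to0$, $z\in B_\delta(x_0)\setminus S$.
\end{lem}

\begin{proof}
Let $z_k\in B_\delta(x_0)\setminus S$ with $r_k:=\dist(z_k,S)=|z_k-x_k|\to0$ and $x_k\in S$. For $\delta$ small we have $x_k\in K_0\cap F$. By Corollary \ref{sign} and Proposition \ref{key}, a subsequence of $u_{x_k,r_k}$ converges to a solution \eqref{1d} with $\lambda\ge1$. Since $x_k\in\overline Z$, Lemma \ref{thr} gives $\lambda=1$.

We may assume that $(z_k-x_k)/r_k\to\zeta$. By Lemma \ref{cpt}, the disk $B_1(\zeta)$ does not meet the interior of $\Sigma$. The rescalings of $h$ are harmonic near $\zeta$ and converge there to $1$ in $L^2$. So $h(z_k)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5} a)]
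We may assume that $x_0$ is positive, that $B_{2\delta}(x_0)\subset\Omega$, and that Lemma \ref{hone} holds. A bounded component $D$ of $\mathbb C\setminus K_0$ is compactly contained in $\Omega$. Comparing $u$ with $u-u\chi_D$ shows that $D\subset Z$, so we may add these components to $K_0$. Then there is a conformal map $\phi$ from the unit disk onto $(\mathbb C\cup\{\infty\})\setminus K_0$.

Let $\mathcal E$ be the set of points of the unit circle at which $x_0$ is a cluster value of $\phi$. It is compact and nonempty. Fix $\zeta_0\in\mathcal E$.

\emph{Step 1: $\phi$ is continuous at $\zeta_0$.} Let $G_\rho$ and $C_\rho$ be the images of the parts of $B_\rho(\zeta_0)$ and $\p B_\rho(\zeta_0)$ inside the unit disk. Then $|G_\rho|\to0$ as $\rho\to0$. By the length-area lemma (see \cite[Chapter 2]{Po}), the length of $C_\rho$ tends to $0$ along a sequence.

Let $z\in G_\rho\cap B_{\delta/2}(x_0)$ and $r:=\min\{\dist(z,C_\rho),\delta/2\}$. The function $u\chi_{G_\rho}$ is a piece of $u$ in $B_r(z)$. It does not vanish identically near $z$, since $z\notin S$. Lemma \ref{nd} and Theorem \ref{T2} give $r^2\le C|G_\rho|$. Along our sequence, the diameter of $G_\rho\cap B_{\delta/2}(x_0)$ therefore tends to $0$. Since $G_\rho$ is connected and $x_0\in\overline G_\rho$, the sets $G_\rho$ shrink to $x_0$.

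\emph{Step 2: $\phi$ extends holomorphically near $\zeta_0$.} After a M\"obius change of variable, $\zeta_0=0$ and $\phi$ maps an upper half-disk $B^+$ into $B_\delta(x_0)\setminus S$, with $\dist(\phi(\zeta),K_0)\to0$ as $\operatorname{Im}\zeta\to0$. On $\phi(B^+)$, let $\Phi$ be holomorphic with $\operatorname{Re}\Phi=h$, and set $g:=e^{\Phi/2}$. By Lemma \ref{hone} and Schwarz reflection, $\Phi\circ\phi$ extends holomorphically across the real axis. In a smaller half-disk we thus have $|1-h\circ\phi|\le C\operatorname{Im}\zeta$.

Since $4u_{z\bar z}=h$, we have $g_z=h_zg=(4u_{zz}\,g)_{\bar z}$. So there is a function $\psi$ on $\phi(B^+)$ with
\[
d\psi=g\,(d\bar z+4u_{zz}\,dz).
\]
As $\psi_{\bar z}=g$, the function $T:=\bar z-\psi/g$ is holomorphic. Moreover,
\[
d(\psi-4u_z\,g)=g\,(1-h)\,d\bar z-4u_z\,dg .
\]
Hence the gradient of $(\psi-4u_zg)\circ\phi$ is bounded by
\[
C\left(\operatorname{Im}\zeta\,|\phi'(\zeta)|+|\nabla u|(\phi(\zeta))\right)\le C\dist(\phi(\zeta),K_0),
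\]
where we used Koebe's $1/4$ theorem and Theorem \ref{T2}. This tends to $0$ uniformly as $\operatorname{Im}\zeta\to0$. So $(\psi-4u_zg)\circ\phi$ has a constant boundary value on the real axis, which we normalize to be $0$.

It follows that $\bar\phi-T\circ\phi\to0$ as $\operatorname{Im}\zeta\to0$. In other words, the imaginary part of $\phi+T\circ\phi$ and the real part of $\phi-T\circ\phi$ tend to $0$. Both functions extend by reflection, and so does $\phi$.

\emph{Step 3.} The points of $\mathcal E$ are isolated zeros of $\phi-x_0$, so they are finite in number. Let $k_1,\dots,k_l$ be their orders. Near $x_0$, the complement of $S$ is the union of the images of $l$ small half-disks, and these have openings $k_i\pi$ at $x_0$. Since $\phi$ is injective in the unit disk, $\sum k_i\le2$.

If $l=1$, we have an analytic arc or a cusp. If $l=2$, we have two tangent analytic arcs. They do not coincide near $x_0$, because $x_0\in\overline Z$. By analyticity, $x_0$ is an isolated point of their intersection.
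\end{proof}

For part b) we use the $\eps$-regularity theorem at flat points from \cite{LN}: \emph{there is $\eps>0$ such that, if $u$ is a minimizer in $B_1$ and $\|u-\frac12(x_2^+)^2\|_{H^1(B_1)}\le\eps$, then in $B_{1/2}$ the set $P(u)$ is the region above the graph of an analytic function, whose $C^1$ norm tends to $0$ with this distance.}

\begin{proof}[Proof of Theorem \ref{T5} b)]
Let $N\subset\Omega$ be a compact neighborhood of $\Gamma$, and let $K_0$ be the component of $S\cap N$ which contains $\Gamma$. Call a point of $\Gamma\cap\p S$ \emph{bad} if it is a limit of points of $S\setminus K_0$. By Corollary \ref{sign} and the remark after Lemma \ref{flat}, $\Gamma$ contains finitely many corners. So it suffices to show that there are finitely many bad points.

Otherwise, there are bad points $x_k\to x_0$ with $x_k\ne x_0$. Flat points are not bad, by the theorem just quoted, and therefore $\Theta(x_0)=2\pi$. Choose $p_k\in S\setminus K_0$ with $|p_k-x_k|=o(|x_k-x_0|)$. Let $q_k\in K_0$ be a nearest point to $p_k$, and set $r_k:=|p_k-q_k|$. Then
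\[
q_k\in F,\qquad r_k=o(|q_k-x_0|),\qquad K_0\cap B_{r_k}(p_k)=\emptyset .
\]
By Proposition \ref{key} applied to $K_0$, we may assume that $u_{q_k,r_k}$ converges to a solution \eqref{1d}, and that $(p_k-q_k)/r_k\to p\in\Sigma$.

Suppose that $\Sigma$ is a strip or a half-plane. The quoted theorem, applied in a fixed small disk around $0$, shows that the rescalings of $K_0$ contain a fixed interior point of $\Sigma$. By Lemma \ref{cpt}, they eventually contain every compact subset of the interior of $\Sigma$. This is impossible, since $B_1(p)$ meets that interior.

Suppose that $\Sigma$ is a line. Then Lemma \ref{sep} applies to $K_0$ at $q_k$ with $r=r_k$, and $K_0$ separates two points $q_k\pm r_k\nu_k$ in a disk of radius much larger than $r_k$. But the broken line through
\[
q_k+r_k\nu_k,\qquad p_k+\tfrac12r_k\nu_k,\qquad p_k-\tfrac12r_k\nu_k,\qquad q_k-r_k\nu_k
\]
does not meet $K_0$. Indeed, after rescaling, its two outer segments stay at a fixed distance from $\Sigma$, while the middle one lies in $B_{r_k}(p_k)$. This contradiction ends the proof.
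\end{proof}

\end{document}
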